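\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}{Setting}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Os}{\mathscr{O}}
\newcommand{\Ms}{\mathscr{M}}
\newcommand{\Fs}{\mathscr{F}}
\newcommand{\Ts}{\mathscr{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Fb}{\bar{F}}
\newcommand{\ph}{\varphi}
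\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Descent of nef divisors in arbitrary characteristic]{Descent of nef divisors to bounded models in arbitrary characteristic \textit{via} potential theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nef divisors on the birational models of a projective variety over an algebraically closed field. In characteristic~0, C.~Birkar used the minimal model program to show that those of bounded degree and bounded Cartier index descend to a bounded family of models. Here, we prove this in every dimension and every characteristic, with bounds that do not depend on the field. The main step is to show that a nef b-divisor with integer coefficients is $\Q$-Cartier. It relies on potential theory on the Berkovich line and does not require resolution of singularities.
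\end{abstract}

\maketitle

\section{Introduction}

Let~$k$ be an algebraically closed field and~$X$ be a normal projective variety of dimension~$n$ over~$k$. Let~$M$ be a nef Cartier divisor on some birational model of~$X$. One says that~$M$ descends to another model~$X'$ if, on a common higher model, it agrees with the pull-back of a $\Q$-Cartier divisor on~$X'$.

The model on which~$M$ is given may be arbitrarily complicated. Assume, however, that the degrees of~$X$ and of the image of~$M$ in~$X$ are bounded. Does~$M$ descend to a model that belongs to a bounded family?

This question is central to the boundedness theory of generalised pairs. S.~Filipazzi answered it for surfaces (see~\cite{Fil}). C.~Birkar answered it in characteristic~0 and derived from it the descending chain condition for volumes of generalised pairs, together with several boundedness theorems (see~\cite{Bir}). His proof builds on resolution of singularities, the minimal model program and the boundedness of crepant models. In positive characteristic these tools are missing in general and, to our knowledge, the question was open for $n\ge 3$. We answer it in every dimension, uniformly in the characteristic (theorem~\ref{thm:bounded}). We deduce the answer from a finiteness property of a single b-divisor: a limit of nef divisors on higher and higher models descends to one model as soon as its coefficients are integers (theorem~\ref{thm:cartier}).

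The proof of this property goes by induction on~$n$. After taking a norm, the function field is of the form~$F(z)$. Over each divisorial valuation~$w$ of~$F$, the b-divisor gives a subharmonic function on a Berkovich line, and integrality forces its Laplacian to be a finite sum of Dirac masses. We show that the energy and the weighted Chebyshev constants of this function, viewed as functions of~$w$, are built from nef b-divisors on~$F$ with bounded denominators. By induction, they are $\Q$-Cartier.

It remains to see that the Chebyshev polynomials themselves can be chosen in a finite set. This follows from a Hartogs-type statement: a family of discs that obeys a maximum principle admits algebraic centres. In characteristic~$p$, a Galois-stable disc need not contain a rational point, and we produce the centres as roots of equations given by additive polynomials.

Boundedness is then a matter of compactness. A sequence of counterexamples has a limit over an ultraproduct of the ground fields, and this limit descends to a smooth alteration. Since multiplicities at points are integers, almost all terms of the sequence descend there too.

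Our results have two limitations. The bounds are not explicit. Moreover, when $n\ge4$ and the characteristic is small, the bounded birational model is only normal and it is a bounded multiple of~$M$ that is Cartier on it.

\begin{setting}
Throughout, $k$~is an algebraically closed field of arbitrary characteristic. Varieties are integral. A function field is a finitely generated extension of~$k$, and its dimension is its transcendence degree. Valuations are trivial on~$k$ and we write $|f|_v=\exp(-v(f))$.
\end{setting}

\section{Definitions}

We view V.~Shokurov's b-divisors as functions on valuations, as in~\cite{BFJ}. Since we cannot work with smooth models, we use a definition of nefness that is \textit{a priori} weaker than the usual one, and we prove the properties that we need.

\subsection{b-divisors}\label{sec:bdiv}

Let~$K$ be a function field of dimension~$n$. A \emph{model} of~$K$ is a normal projective variety with function field~$K$. An \emph{alteration} of~$K$ is a model of a finite extension of~$K$. Every model is dominated by a smooth alteration (see~\cite{dJ}).

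We denote by~$\V(K)$ the set of valuations $c\cdot\ord_E$, where $c\in\Q_{>0}$ and~$E$ is a prime divisor on a model. They are exactly the $\Q$-valued valuations whose residue field has transcendence degree $n-1$. The restriction of such a valuation to a subfield $F\supset k$ is trivial or belongs to~$\V(F)$. If~$\bar K$ is an algebraic closure of~$K$, we denote by~$\V(\bar K)$ the set of extensions to~$\bar K$ of the elements of~$\V(K)$.

\begin{definition}
A \emph{b-divisor} on~$K$ is a map $\ph\colon\V(K)\to\R$ such that $\ph(cv)=c\,\ph(v)$. It is \emph{integral} if $\ph(\ord_E)\in\Z$ for every~$E$. It has \emph{bounded denominators} if a positive integer multiple of it is integral.

Let~$U$ be a normal variety with function field~$K$. The \emph{trace}~$\ph_U$ is the formal sum $\sum_{E\subset U}\ph(\ord_E)E$. We say that~$\ph$ is \emph{determined} on~$U$ by a $\Q$-Cartier $\Q$-divisor~$L$ if $\ph(v)=v(L)$ for every~$v$ centred on~$U$. We say that~$\ph$ is \emph{$\Q$-Cartier} if it is determined on a model.
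\end{definition}

We call a b-divisor \emph{principal} if it has the form $\frac1m\log|f|$, and \emph{elementary} if it has the form $\frac1m\log\max(|f_1|,\dots,|f_s|)$, with $m\ge1$ and $f,f_a\in K^*$. A very ample divisor determines an elementary b-divisor. Hence the $\Q$-Cartier b-divisors are the differences of elementary ones. In particular, they are stable under $\max$ and $\min$, and under pull-back to a larger function field, the value at the trivial valuation being~0.

\begin{remark}\label{rem:general}
Let $f_1,\dots,f_s$ be elements of a $k$-vector space endowed with finitely many ultrametric seminorms, for the trivial absolute value on~$k$. A general $k$-linear combination~$f$ of the~$f_a$ satisfies $|f|=\max_a|f_a|$ for each seminorm, since the bad coefficients lie in finitely many proper subspaces of~$k^s$.
\end{remark}

Let $K'/K$ be a finite extension. We use the same letter for a b-divisor on~$K$ and its pull-back to~$K'$. The \emph{norm} of a b-divisor~$\ph$ on~$K'$ is the b-divisor on~$K$ defined by
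\[(\Nm\ph)(\ord_E)=\sum_{E'|E}[k(E'):k(E)]\,\ph(\ord_{E'}).\]
Pull-backs and norms preserve integrality. We have $\Nm\log|f|=\log|\Nm f|$, and $\Nm\ph=[K':K]\,\ph$ if~$\ph$ comes from~$K$.

Let $Y'\to X'$ be a finite morphism between models of~$K'$ and~$K$. A Cartier divisor on~$Y'$ is principal locally over~$X'$, so the norm of its b-divisor is determined by a Cartier divisor on~$X'$. By flattening (see~\cite{RG}) and normalisation, there exist such morphisms with~$Y'$ and~$X'$ dominating any given models. Hence norms of $\Q$-Cartier b-divisors are $\Q$-Cartier, and a b-divisor on~$K$ is $\Q$-Cartier as soon as its pull-back to~$K'$ is.

\subsection{Nefness}

\begin{definition}\label{def:nef}
A b-divisor~$\ph$ is \emph{nef} if there is a $\Q$-Cartier b-divisor~$\theta$ such that~$\ph$ lies in the closure, for pointwise convergence, of the set of principal b-divisors $u\le\theta$. We call these~$u$ \emph{approximants}.
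\end{definition}

The next lemma shows that this covers nef $\Q$-Cartier divisors on models. In characteristic~0, it also covers the b-divisors with rational coefficients whose class is nef in the sense of~\cite{DF}.

\begin{lemma}
Let~$\ph$ be a b-divisor on~$K$. Assume that every model is dominated by an alteration~$Y$ such that~$\ph_Y$ is a $\Q$-Cartier $\Q$-divisor whose class lies in the closure of the movable cone. Then~$\ph$ is nef.
\end{lemma}
\begin{proof}
Fix a model~$X$, an effective ample divisor~$H$ on~$X$ and a Cartier divisor $\theta\ge\ph_X+H$. Let~$S$ be a finite subset of~$\V(K)$. Choose $Y\to X$ as in the statement such that all the extensions of the elements of~$S$ are centred at prime divisors of~$Y$. On~$Y$, write $H\sim_\Q A+E$ with~$A$ ample and~$E$ effective. For a rational number $\eps\in(0,1)$, the divisor $\ph_Y+\eps A$ is $\Q$-linearly equivalent to an effective $\Q$-divisor~$\Delta$ that contains none of these prime divisors. Then $\ph_Y+\eps H-\Delta-\eps E$ determines a principal b-divisor. Its norm, divided by $[k(Y):K]$, is at most~$\theta$ and tends to~$\ph$ on~$S$ when $\eps\to0$.
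\end{proof}

\begin{lemma}\label{lem:norm}
Sums of nef b-divisors are nef, and so are their pull-backs and norms along finite extensions. If $K'/K$ is finite and~$\ph$ is nef on~$K'$, then $\Nm\ph-\ph$ is nef on~$K'$.
\end{lemma}
\begin{proof}
The first sentence follows from the definition. Let~$K''$ be a normal closure of $K'/K$. On~$K''$, the b-divisor $\Nm\ph$ is the inseparable degree of $K'/K$ times the sum of the pull-backs of~$\ph$ by the $K$-embeddings $K'\to K''$. Indeed, this holds for principal b-divisors, hence in general by weak approximation and linearity. So $\Nm\ph-\ph$ is nef on~$K''$, and we take its norm to~$K'$.
\end{proof}

\begin{lemma}\label{lem:degree}
Let~$\ph$ be a nef b-divisor with bounded denominators and~$A$ be an ample divisor on a model~$Y$.
\begin{enumerate}[\it i)]
\item The trace~$\ph_Y$ is a finite sum and $\ph_Y\cdot A^{n-1}\ge0$.
\item If~$Y$ is smooth, $n\ge2$ and~$E$ is a prime divisor, then $\ph_Y\cdot E\cdot A^{n-2}\ge0$.
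\item If~$\ph$ is determined on~$Y$, then~$\ph_Y$ is nef in the usual sense.
\end{enumerate}
\end{lemma}
\begin{proof}
For an approximant~$u$, the divisor $\theta_Y-u_Y$ is effective and has the same degree as~$\theta_Y$. Passing to the limit on finite sets of prime divisors, we find
\[\sum_E(\theta-\ph)(\ord_E)\,(E\cdot A^{n-1})\le\theta_Y\cdot A^{n-1}.\]
The terms are non-negative with bounded denominators, whence~\textit{i)}.

The coefficients of $u_Y-\ph_Y$ tend to~0 on~$E$ and on the support of $\theta_Y-\ph_Y$, and they are non-positive elsewhere. Hence $0=u_Y\cdot E\cdot A^{n-2}\le\ph_Y\cdot E\cdot A^{n-2}+o(1)$, which is~\textit{ii)}.

For $n=1$, \textit{iii)} follows from~\textit{i)}. For $n\ge2$, any curve in~$Y$ is the image of a prime divisor~$E$ on a smooth alteration, to which we apply~\textit{ii)}.
\end{proof}

We now state a version of the negativity lemma.

\begin{lemma}\label{lem:neg}
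Let~$\ph$ be a nef b-divisor on~$K$. Let~$U$ be a normal variety with function field~$K$ and~$L$ be a $\Q$-Cartier $\Q$-divisor on~$U$ such that $\ph_U\le L$.
\begin{enumerate}[\it i)]
\item We have $\ph(v)\le v(L)$ for every~$v$ centred on~$U$.
\item If~$U$ is smooth and the inequality is strict for some~$v$, then it is strict for the order of vanishing $\ord_y$ at some closed point $y\in U$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that~$U$ is affine and, after subtracting a principal b-divisor, that $L=0$. Let $g\in\Os(U)\setminus\{0\}$ vanish on the support of~$\theta_U$, and let $\eps\in\Q_{>0}$. If the approximant~$u$ is close enough to~$\ph$, then $u+\eps\log|g|$ has non-positive trace on~$U$. It is thus of the form $\frac1m\log|h|$ with $h\in\Os(U)$. This gives $u(v)\le\eps\,v(g)$, whence~\textit{i)}.

Let~$y$ be a smooth closed point of the closure of the centre~$\xi$ of~$v$. By Izumi's theorem (see~\cite{Rees}), there is $C>0$ such that $v(h)\le C\ord_\xi(h)\le C\ord_y(h)$ for every $h\in\Os(U)$. In the limit, we get $-\ph(v)\le-C\ph(\ord_y)$.
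\end{proof}

\begin{corollary}\label{cor:norm}
Let $K'/K$ be a finite extension and~$\ph$ be an integral nef b-divisor on~$K'$. If $\Nm\ph$ is determined on a smooth alteration~$Y$ of~$K'$, then~$\ph$ is determined on~$Y$ by a Cartier divisor.
\end{corollary}
\begin{proof}
The b-divisors~$\ph$ and $\Nm\ph-\ph$ are integral and nef, so their traces on~$Y$ are Cartier divisors. By lemma~\ref{lem:neg}, each is at most the b-divisor determined by its trace. The sum of these two inequalities is an equality.
\end{proof}

\begin{lemma}\label{lem:poly}
Let~$\ph$ be a nef b-divisor on $k(x_1,\dots,x_n)$ whose trace on~$\A^n$ is zero, and let~$R$ be a non-zero polynomial. Then~$\ph$ is a pointwise limit of b-divisors $\frac1m\log|P|$, where~$P$ is a polynomial prime to~$R$.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_s$ be the irreducible polynomials that divide~$R$ or define a component of~$\theta_{\A^n}$. For an approximant $\frac1m\log|f|$, set $P=f\prod_i g_i^{-\ord_{g_i}(f)}$. It is a polynomial prime to~$R$, and $\ord_{g_i}(f)/m$ tends to~0.
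\end{proof}

\section{The results}

\subsection{Statements}

\begin{theorem}\label{thm:cartier}
Every nef b-divisor with bounded denominators is $\Q$-Cartier.
\end{theorem}

\begin{theorem}\label{thm:bounded}
For all integers $n,r\ge1$, there is a constant $C=C(n,r)$ with the following property. Let~$X$ be a normal projective variety of dimension~$n$ over any algebraically closed field~$k$, let~$H$ be a very ample divisor on~$X$ and let~$M$ be an integral nef b-divisor on~$k(X)$. Assume that $H^n\le r$ and $M_X\cdot H^{n-1}\le r$. Then there are a model $\pi\colon X'\to X$, a positive integer $m\le C$ and a very ample divisor~$A$ on~$X'$ such that
\begin{enumerate}[\it i)]
\item $mM$ is determined on~$X'$ by a Cartier divisor;
\item $A^n\le C$, and the divisors $A-\pi^*H$ and $A-mM_{X'}$ are ample;
\item $X'$ is smooth and $m=1$ if $n\le3$, or if the characteristic of~$k$ is~$0$ or greater than~$C$.
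\end{enumerate}
\end{theorem}

The question of the introduction is the case where~$M$ comes from a nef Cartier divisor on a model. The closest earlier results that we know are the following.
\begin{enumerate}[\it i)]
\item For nef Cartier divisors on surfaces, S.~Filipazzi bounded the number of necessary blow-ups by the drop of the self-intersection (see~\cite{Fil}). We use this argument in lemma~\ref{lem:fibre}.
\item In characteristic~0, and for~$M$ already known to be Cartier on some model, theorem~\ref{thm:bounded} is due to C.~Birkar, who also keeps track of a boundary divisor (see~\cite{Bir}).
\item The toric case of theorem~\ref{thm:cartier} amounts to K.~Kedlaya's criterion for a convex function with integral values to be polyhedral (see~\cite{KedSS} and~\cite{KT}).
\item In characteristic~0, K.~Kedlaya proved that the irregularity b-divisor of a flat meromorphic connection is Cartier and relatively nef (see~\cite{KedII} and~\cite{KedIII}). His proof also proceeds by an induction through Berkovich discs, but it depends on the structure theory of differential modules.
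\end{enumerate}

\begin{remark}
Rational coefficients are not enough in theorem~\ref{thm:cartier}. On $k(x,y)$, the supremum over $s\in[0,1]\cap\Q$ of $s^2\log|x|+(1-s)^2\log|y|$ is nef and has rational coefficients. Its value is $-ab/(a+b)$ when $v(x)=a>0$ and $v(y)=b>0$, so it is not $\Q$-Cartier. This function appears in~\cite{BKK}.
\end{remark}

Let us record a consequence. For a big $\Q$-Cartier $\Q$-divisor~$D$ on a model, let $\sigma_v(D)$ be the infimum of $v(D')$ over the effective $\Q$-divisors $D'\sim_\Q D$. A \emph{rational Zariski decomposition} of~$D$ is an equality $D=P+N$ of $\Q$-Cartier $\Q$-divisors on a higher model, with~$P$ nef, $N$~effective and $H^0(mP)=H^0(mD)$ for sufficiently divisible~$m$.

\begin{corollary}
The divisor~$D$ has a rational Zariski decomposition if, and only if, the numbers $\sigma_{\ord_E}(D)$ are rational with bounded denominators.
\end{corollary}
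\begin{proof}
The b-divisor $v\mapsto v(D)-\sigma_v(D)$ is the supremum of the principal b-divisors below~$D$. It is nef by remark~\ref{rem:general}. If it has bounded denominators, it is determined by a nef divisor~$P$, by theorem~\ref{thm:cartier} and lemma~\ref{lem:degree}, and this gives the decomposition. Conversely, given a decomposition, we have $\sigma_v(P)=0$ because~$P$ is nef and big, so $\sigma_v(D)=v(N)$.
\end{proof}

\subsection{Potential theory}\label{sec:pot}

In this section, $\Omega$~is an algebraically closed extension of~$k$ endowed with a valuation with value group~$\Q$. We fix an integer $d\ge1$.

A \emph{disc} is a closed disc in~$\Omega$ with radius in~$|\Omega|$. It is \emph{proper} if its radius is positive. Discs are the points of types~1 and~2 of the Berkovich line. For a polynomial~$Q$ and a product of discs~$\xi$, we denote by~$|Q|_\xi$ the maximum of~$|Q|$ on~$\xi$. The letter~$\gamma$ stands for the unit disc or polydisc, so that~$|Q|_\gamma$ is the Gauss norm. For two discs $\xi$ and~$\zeta$, we set $\delta(\xi,\zeta)=\log|z-z'|_{\xi\times\zeta}$.

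\begin{definition}
A \emph{potential of degree~$d$} is a function on discs of the form
\[u=c+\sum_i m_i\,\delta(\cdot,\zeta_i),\qquad c\in\R,\quad m_i\in\Q_{>0},\quad\sum_i m_i=d,\]
where the sum is finite. The discs~$\zeta_i$ are its \emph{poles} and the~$m_i$ its \emph{masses}. It is \emph{smooth} if all its poles are proper. For a function~$\chi$ on discs, we set
\[T_u\chi=c+\frac1d\sum_i m_i\,\chi(\zeta_i).\]
\end{definition}

The constant, the poles and the masses are determined by~$u$. A polynomial~$P$ of degree $e\ge1$ gives a potential $u_P=\frac de\log|P|$ of degree~$d$. If~$u$ and~$\chi$ are potentials of degree~$d$ and~$\chi$ is smooth, then the symmetry of~$\delta$ gives
\begin{equation}\label{eq:sym}
T_u\chi=T_\chi u.
\end{equation}

We need two standard facts, for which we refer to~\cite[chapters~5 and~8]{BR}.
\begin{enumerate}
\item[(P1)] If $P_1,\dots,P_s\in\Omega[z]$ have no common root and maximal degree $e\ge1$, then $\log\max_a|P_a|$ is a smooth potential of degree~$e$ with integer masses. This is its Riesz decomposition.
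\item[(P2)] If~$u$ is a smooth potential of degree~$d$ and $\deg P\le d$, then $\log|P|-u$ attains its maximum at a pole of~$u$. This is the maximum principle on the complement of the poles in the projective line.
\end{enumerate}

Let us pass to several variables. We say that a function~$\chi$ of $j+1$ discs $\xi_0,\dots,\xi_j$ is \emph{admissible} if
\begin{equation}\label{eq:adm}
\chi=\frac1m\log\max_a|Q_a|
\end{equation}
for finitely many $Q_a\in\Omega[z_0,\dots,z_j]$ of degree at most~$md$ in each variable, and if moreover $\chi-\sum_l\psi(\xi_l)$ is bounded below for some smooth potential~$\psi$ of degree~$d$. Fix all the discs but one and expand the~$Q_a$ on them. By~(P1), we see that~$\chi$ is a smooth potential of degree~$d$ in the remaining variable.

For potentials $u_0,\dots,u_j$ of degree~$d$, let $T_{u_0,\dots,u_j}\chi$ be the number obtained by applying~$T_{u_l}$ to the variable~$\xi_l$ for every~$l$. The order does not matter.

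\begin{lemma}\label{lem:res}
Let~$\chi$ be admissible, written as in~\eqref{eq:adm}.
\begin{enumerate}[\it i)]
\item Fix~$l$ and the potentials $u_{l'}$ for $l'\ne l$. There is a finite set of proper discs such that, for any $\eps\ge0$, two choices of~$u_l$ that differ by at most~$\eps$ on this set give values of $T_{u_0,\dots,u_j}\chi$ that differ by at most~$\eps$.
\item Let $P_l\in\Omega[z]$ have degree $e_l\ge1$ and leading coefficient~$p_l$, for $0\le l\le j$. Let~$Q$ be a $k$-linear combination of the~$Q_a$. Set $e=e_0\cdots e_j$ and
\[R=\prod_l p_l^{mde/e_l}\prod_\alpha Q(\alpha_0,\dots,\alpha_j),\]
where~$\alpha_l$ runs through the roots of~$P_l$, with multiplicity. Then~$R$ lies in the field generated by the coefficients of~$Q$ and the~$P_l$, and
\[\frac1{me}\log|R|\le\chi(\gamma)+\sum_l u_{P_l}(\gamma).\]
If~$Q$ is general, then $\frac1{me}\log|R|=T_{u_{P_0},\dots,u_{P_j}}\chi$.
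\end{enumerate}
\end{lemma}
\begin{proof}
Applying all the operators but the $l$-th yields a convex combination of smooth potentials plus a constant, hence a smooth potential~$\chi_l$ of degree~$d$. By~\eqref{eq:sym}, we have $T_{u_0,\dots,u_j}\chi=T_{\chi_l}u_l$. So the poles of~$\chi_l$ satisfy~\textit{i)}.

The product over~$\alpha$ is the determinant of multiplication by~$Q$ modulo $P_0(z_0),\dots,P_j(z_j)$, which gives the first claim of~\textit{ii)}. The inequality follows from $|Q(\alpha)|\le|Q|_\gamma\prod_l\max(1,|\alpha_l|)^{md}$. The equality follows from remark~\ref{rem:general}.
\end{proof}

Now let~$u$ be a smooth potential of degree~$d$. For $Q\in\Omega[z_0,\dots,z_j]$ of degree at most~$d$ in each variable, we set
\begin{equation}\label{eq:norm}
\|Q\|=\max_{\xi_0,\dots,\xi_j}\ |Q|_{\xi_0\times\dots\times\xi_j}\exp\Big(-\sum_l u(\xi_l)\Big).
\end{equation}
By~(P2), applied to one variable at a time, the maximum is attained at a tuple of poles of~$u$.

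For $0\le j\le d$, a \emph{Chebyshev polynomial} of degree~$j$ is a monic polynomial of degree~$j$ in~$\Omega[z]$ of minimal norm. We denote by~$\tau_j$ the logarithm of this norm. The proof of the next lemma is M.~Bhargava's greedy construction (see~\cite{Bha}).

\begin{lemma}\label{lem:cheb}
Chebyshev polynomials exist. Any choice $P_0,\dots,P_d$ of them, one in each degree, is orthogonal: $\|\sum c_jP_j\|=\max|c_j|\,\|P_j\|$. Moreover, if $V_j=\prod_{0\le a<b\le j}(z_b-z_a)$, then
\[\tau_0+\dots+\tau_j=\log\|V_j\|.\]
\end{lemma}
\begin{proof}
Define inductively $B_l=\prod_{a<l}(z-y_a)$, a pole~$\zeta_l$ and a point $y_l\in\zeta_l$ such that $\|B_l\|=|B_l(y_l)|\exp(-u(\zeta_l))$. Given $P=\sum c_lB_l$, evaluate it at~$y_l$, where~$l$ is the smallest index for which $|c_l|\,\|B_l\|$ is maximal. This gives $\|P\|\ge|c_l|\,\|B_l\|$. Hence the~$B_l$ are orthogonal, so they are Chebyshev polynomials. Any other choice differs from this one by a unitriangular isometry.

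Finally, we have $V_j=\det(B_l(z_a))_{0\le l,a\le j}$, so $\|V_j\|\le\prod_{l\le j}\|B_l\|$. At $(y_0,\dots,y_j)$ the matrix is triangular, which gives the reverse inequality.
\end{proof}

\subsection{Families of discs}

In this section, $U$~is a smooth affine variety of dimension $s\ge1$ with function field~$F$, and~$\Fb$ is an algebraic closure of~$F$. We identify proportional valuations.

By a \emph{variety over~$U$}, we mean a normal variety~$U'$ whose function field is a finite extension of~$F$ inside~$\Fb$ and such that the induced rational map to~$U$ is a morphism. We denote by $W(U')\subset\V(\Fb)$ the set of valuations centred on~$U'$, and by~$W^1(U')$ the subset of those that lie over a prime divisor of~$U'$.

Let $j\ge1$. We endow~$\Fb^j$ with the maximum norm. A \emph{family of unit polydiscs} assigns to each $w\in W(U)$ a closed polydisc of radius~1 in~$\Fb^j$ for~$|\cdot|_w$. We denote by~$x(w)$ any of its points. We consider the following conditions.
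\begin{enumerate}
\item[(a)] For every $\sigma\in\Aut(\Fb/F)$ and every~$w$, we have $|\sigma(x(w\circ\sigma))-x(w)|_w\le1$.
\item[(b)] We have $|x(w)|_w\le1$ over all but finitely many prime divisors of~$U$.
\item[(c)] Let~$U'$ be a variety over~$U$ and $(y,t)\in k(U')\times k(U')^j$. If the inequality
\begin{equation}\label{eq:ineq}
\max(|y|_w,|t-y\,x(w)|_w)\le1
\end{equation}
holds on~$W^1(U')$, then it holds on~$W(U')$.
\end{enumerate}

We begin with the case where the polydiscs have rational centres in codimension~1.

\begin{lemma}\label{lem:linear}
Assume that~{\rm(b)} holds and that~{\rm(c)} holds for the open subsets of~$U$. Assume also that, for each prime divisor~$E$ of~$U$, there is $x_E\in F^j$ such that $|x_E-x(w)|_w\le1$ for all~$w$ over~$E$. Then there is $x_U\in F^j$ such that $|x_U-x(w)|_w\le1$ for all $w\in W(U)$.
\end{lemma}
\begin{proof}
For $U'\subset U$ open, let $\Ms(U')$ be the set of pairs $(y,t)\in F\times F^j$ that satisfy~\eqref{eq:ineq} on~$W^1(U')$. This defines a coherent reflexive sheaf, since we may take $x_E=0$ for all but finitely many~$E$. Its stalk at~$E$ has a basis made of $(1,x_E)$ and the standard basis of $\{0\}\times F^j$. The coordinate~$y$ gives an exact sequence
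\[0\to\Os_U^j\to\Ms\to\Os_U\]
whose last map is surjective in codimension~1.

Let~$b$ be a point of codimension~2. Since $\Os_{U,b}$ is regular, the module~$\Ms_b$ is free. Let $(y_a,t_a)_{0\le a\le j}$ be a basis. Its determinant is a unit in codimension~1, hence a unit of~$\Os_{U,b}$. Choose~$w$ with centre~$b$. By~(c), the vectors $(y_a,t_a-y_ax(w))$ have norm at most~1, and they have the same determinant as the basis. Hence $|y_a|_w=1$ for some~$a$, which means that~$y_a$ is a unit of~$\Os_{U,b}$.

So $\Ms\to\Os_U$ is surjective outside a closed subset~$Z$ of codimension at least~3. As~$U$ is smooth and affine, we have $H^1(U\setminus Z,\Os_U)=H^2_Z(U,\Os_U)=0$. Therefore~$\Ms$ has a section $(1,x_U)$ on $U\setminus Z$. It satisfies~\eqref{eq:ineq} on~$W^1(U)$, hence on~$W(U)$.
\end{proof}

In the general case, we first enlarge the polydiscs slightly, as in J.~Ax's lemma (see~\cite{Ax}). We then use an additive polynomial, in the spirit of the equational lemma of M.~Hochster and C.~Huneke (see~\cite{HH} and~\cite{HL}).

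\begin{proposition}\label{prop:hartogs}
If a family of unit polydiscs satisfies {\rm(a)}, {\rm(b)} and~{\rm(c)}, then some finite subset of~$\Fb^j$ meets every polydisc of the family.
\end{proposition}
\begin{proof}
Let $g\in\Os(U)\setminus\{0\}$ vanish on the prime divisors excluded in~(b), and let~$G$ be its zero locus. The statement is local on~$U$. At a closed point, a general choice of $s-1$ regular parameters cuts out a smooth curve that is not contained in~$G$. So we may assume that there is a smooth morphism $U\to\A^{s-1}$ whose restriction to~$G$ is quasi-finite. By lemma~\ref{lem:linear}, we may assume that $G\ne\emptyset$. Let~$O$ be the semi-local ring of~$U$ at the generic points of~$G$, and let $W_G\subset W^1(U)$ be the set of valuations over these points.

Choose one valuation~$w$ over each component of~$G$, and a finite normal extension $F_1/F$ containing the coordinates of the corresponding points~$x(w)$. The extensions of a valuation to~$\Fb$ are conjugate. Hence, by~(a), the polydisc at any $w\in W_G$ meets~$F_1^j$, and this intersection only depends on the restriction of~$w$ to~$F_1$. By weak approximation, there is $x_G\in F_1^j$ that lies in all these polydiscs. By~(a) again,
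\begin{equation}\label{eq:cocycle}
|\sigma x_G-x_G|_w\le1\qquad(w\in W_G,\ \sigma\in\Aut(F_1/F)).
\end{equation}
In characteristic~0, we replace~$x_G$ by the average of its conjugates and conclude by lemma~\ref{lem:linear}. From now on, the characteristic is $p>0$.

\smallskip
\emph{Step 1: approximate centres.} Let~$F_2$ be the separable closure of~$F$ in~$F_1$, let~$\Gamma$ be its Galois group and let~$O_2$ be the integral closure of~$O$ in~$F_2$. The $O$-module $H^1(\Gamma,O_2)$ is finitely generated, and it is torsion because $H^1(\Gamma,F_2)=0$. So it has finite length and is killed by some power~$g^N$.

Let~$q$ be a large power of~$p$. The coordinatewise power~$x_G^q$ lies in~$F_2^j$ and, by~\eqref{eq:cocycle}, the map $\sigma\mapsto\sigma x_G^q-x_G^q$ is a cocycle with values in~$O_2^j$. Hence $g^Nx_G^q\in F^j+O_2^j$.

Set $h=g^{N/q}$ and consider the unit polydiscs centred at $h\,x(w)$, over the smooth variety $\Spec\Os(U)^{1/q}$. We have just seen that they have rational centres over the components of~$G$, and they contain~0 over the other prime divisors. They also satisfy~(c). Indeed, if $(y,t)$ satisfies~\eqref{eq:ineq} in codimension~1 for this family, then~$y$ is regular and $(hy,t)$ satisfies~\eqref{eq:ineq} in codimension~1 for the original one. Lemma~\ref{lem:linear} now provides $x_q\in(F^{1/q})^j$ such that
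\begin{equation}\label{eq:xq}
|x_q-x(w)|_w\le|g|_w^{-N/q}\qquad(w\in W(U)).
\end{equation}
In the rest of the proof, we use~\eqref{eq:xq} in place of~(c). So we may treat each coordinate separately and assume that $j=1$.

\smallskip
\emph{Step 2: an additive equation.} Let $F_0=k(\A^{s-1})$. The components of~$G$ dominate~$\A^{s-1}$, so $F_0\subset O$ and the residue fields of~$O$ at its maximal ideals are finite over~$F_0$. Hence $H^1(\Gamma,O_2)$ is finite-dimensional over~$F_0$, and the classes of the cocycles above are linearly dependent. This means that there is a non-zero additive polynomial $\Lambda=\sum b_iz^{p^i}\in F_0[z]$ such that
\begin{equation}\label{eq:Lambda}
\Lambda(x_G)\in F+O_2.
\end{equation}

Let $S\to\PP^{s-1}$ be a smooth alteration, with $k(S)\subset\Fb$, on which the~$b_i$ define a morphism to a projective space. The component of $U\times_{\PP^{s-1}}S$ with function field $F\cdot k(S)$ is smooth, and it is proper over~$U$. Cover it by finitely many affine open subsets~$U'$ on each of which one of the~$b_i$ divides the others. It is enough to deal with the valuations of one set~$W(U')$. After dividing~$\Lambda$ by this coefficient, which preserves~\eqref{eq:Lambda}, we may assume that all the~$b_i$ are regular on~$U'$ and that one of them is~1.

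The unit discs centred at $\Lambda(x(w))$ form a well-defined family over~$U'$. Let us check that lemma~\ref{lem:linear} applies to it. Over a prime divisor of~$U'$ on which~$g$ does not vanish, the element~$x_q g^{N/q}$ has no pole, because its poles on $\Spec\Os(U)^{1/q}$ lie over~$G$. By~\eqref{eq:xq}, we then have $|x(w)|_w\le1$, and the disc contains~0. A prime divisor on which~$g$ vanishes is quasi-finite over~$S$, hence dominates~$S$, hence lies over a generic point of~$G$. Over it, the disc has a rational centre by~\eqref{eq:Lambda}.

It remains to check~(c) on an open subset $U''\subset U'$. Assume that~$y$ is regular on~$U''$ and that $|t-y\Lambda(x(w))|_w\le1$ on~$W^1(U'')$. Let $N'=N\deg\Lambda$. By~\eqref{eq:xq} and additivity, we have
\[|\Lambda(x_q)-\Lambda(x(w))|_w\le|g|_w^{-N'/q}\qquad(w\in W(U'')).\]
So the element $g^{N'}(t-y\Lambda(x_q))^q$ of~$k(U')$ is regular on~$U''$. It follows that $|t-y\Lambda(x(w))|_w\le|g|_w^{-N'/q}$ on all of~$W(U'')$. Letting~$q$ tend to infinity, we get~(c).

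Lemma~\ref{lem:linear} thus gives $f\in k(U')$ such that $|f-\Lambda(x(w))|_w\le1$ on~$W(U')$. For such a~$w$, the polynomial $\Lambda(z)+\Lambda(x(w))-f$ has integral coefficients and a unit coefficient in positive degree, so it has an integral root. In other words, the disc at~$w$ contains one of the finitely many solutions of $\Lambda(z)=f$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:cartier}}

Let~$\ph$ be an integral nef b-divisor on a function field~$K$ of dimension~$n$. For $n\le1$, the result follows from lemma~\ref{lem:degree},~\textit{i)}. We assume that $n\ge2$ and that the theorem holds for all function fields of dimension $n-1$.

By corollary~\ref{cor:norm}, we may replace~$\ph$ by its norm to a purely transcendental subfield. So we assume that $K=F(z)$, with $F=k(x_1,\dots,x_{n-1})$. After adding some $\log|f|$, we may assume that the trace of~$\ph$ on~$\A^n$ is zero. After adding a multiple of $\log\max(1,|z|)$, we may assume that the value~$d$ of~$\ph$ at the valuation $-\deg_z$ is at least~1.

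\begin{lemma}\label{lem:fibre}
Let $w\in\V(F)$. The space of polynomials of degree at most~$d$ in~$F[z]$ has a basis $B_0,\dots,B_d$ such that $\ph(v)=\log\max_a|B_a|_v$ for every $v\in\V(K)$ that extends~$w$.
\end{lemma}
\begin{proof}
Lifting a transcendence basis of the residue field of~$w$, we find a subfield $k'\subset F$ of dimension $n-2$ on which~$w$ is trivial. Then~$w$ defines a closed point of the regular projective curve~$C$ over~$k'$ with function field~$F$.

Consider the regular surfaces~$S$ obtained from $C\times_{k'}\PP^1$ by repeatedly blowing up closed points. Each is the generic fibre of a morphism from a model of~$K$ to~$\PP^{n-2}$, so the trace~$\ph_S$ is a divisor. It is nef, by the proof of lemma~\ref{lem:degree},~\textit{ii)}. Hence~$\ph_S^2$ is a non-negative integer. If $\pi\colon S'\to S$ is the blow-up of a closed point, we have $\ph_{S'}=\pi^*\ph_S-\mu E$ for some~$\mu$, and $\ph_{S'}^2<\ph_S^2$ unless $\mu=0$. Choose~$S$ with~$\ph_S^2$ minimal. Every element of~$\V(K)$ that is trivial on~$k'$ appears as a divisor after finitely many blow-ups, so~$\ph$ is given by~$\ph_S$ at all of them.

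Let~$S_w$ be the base change of~$S$ to the valuation ring of~$w$. It is obtained from a projective line by blowing up regular closed points, so $H^1(S_w,\Os)=0$. On a proper scheme over a noetherian local ring, with fibres of dimension at most~1 and $H^1(\Os)=0$, a line bundle of non-negative degree on the curves of the closed fibre is globally generated (see~\cite[theorem~12.1]{Lip}). This applies to~$\Os(\ph_S)$, which is $\Os(d\cdot\infty)$ on the generic fibre. We take a basis of its sections on~$S_w$.
\end{proof}

Let $w\in\V(\Fb)$. We apply section~\ref{sec:pot} to $\Omega=(\Fb,w)$. Let $F'\subset\Fb$ be finite over~$F$. A proper disc~$\xi$ defines an element $-\log|\cdot|_\xi$ of $\V(F'(z))$. When~$w$ and~$\xi$ vary, we get all the elements that are non-trivial on~$F'$. In this way, $\ph$~defines a function~$\ph_w$ on proper discs. By lemma~\ref{lem:fibre} and~(P1), it is a smooth potential of degree~$d$ with integer masses. We denote by $\|\cdot\|_w$ and $\tau_j(w)$ the associated norm~\eqref{eq:norm} and Chebyshev constants. These objects are compatible with the action of $\Aut(\Fb/F)$.

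Let us apply lemma~\ref{lem:poly}, including $-\deg_z$ and the hyperplane at infinity of~$\PP^n$ among the valuations at which we approximate. Then $\deg_z(P)/m$ tends to~$d$ and the total degree of~$P$ is~$O(m)$. So there is a multiple~$\theta$ of $\log\max(1,|x_1|,\dots,|x_{n-1}|)$ with the following property.
\begin{enumerate}
\item[(A)] On any finite set of pairs $(w,\xi)$ with~$\xi$ proper, $\ph_w(\xi)$ is approximated arbitrarily well by~$u_P(\xi)$, for a polynomial $P\in F[z]$ such that $u_P(\gamma)\le\theta(w)$ for \emph{all}~$w$. Moreover, $P$~may be chosen prime to any given non-zero polynomial.
\end{enumerate}
In particular, $\ph_w(\gamma)\le\theta(w)$ for all~$w$.

The next result plays the role of the nefness of Deligne pairings.

\begin{proposition}\label{prop:nef}
Let $F'\subset\Fb$ be finite over~$F$. Let $Q\in F'[z_0,\dots,z_j]$ have degree at most~$d$ in each variable, possibly $Q=0$, and let $t_+,t_-$ be elementary b-divisors on~$F'$. For $w\in\V(\Fb)$, set
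\[\chi_w=\max\Big(\log|Q|+t_-(w),\ \sum_l\ph_w(\xi_l)+t_+(w)\Big),\qquad I(Q,t_-,t_+)(w)=T_{\ph_w,\dots,\ph_w}\chi_w.\]
Then $I(Q,t_-,t_+)$ is a nef $\Q$-Cartier b-divisor on~$F'$.
\end{proposition}
\begin{proof}
The function $I=I(Q,t_-,t_+)$ is homogeneous and only depends on the restriction of~$w$ to~$F'$. By the induction hypothesis, it is enough to show that it has bounded denominators and is nef.

Let~$m$ be a common denominator for the expressions of~$t_+$ and~$t_-$. Let~$w$ have value group~$\Z$ on~$F'$, and let $B_0,\dots,B_d$ be as in lemma~\ref{lem:fibre}. The function~$\chi_w$ is admissible, of the form~\eqref{eq:adm} with this~$m$ and with polynomials over~$F'$. By lemma~\ref{lem:res},~\textit{i)}, with $\eps=0$, and remark~\ref{rem:general}, we may replace the $j+1$ potentials~$\ph_w$ one after the other by~$u_{P_l}$ without changing~$I(w)$. Here~$P_l$ is a general combination of the~$B_a$, so it has degree~$d$. By lemma~\ref{lem:res},~\textit{ii)}, we get $md^{j+1}I(w)\in\Z$.

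Now let~$W$ be a finite subset of~$\V(\Fb)$ and let $\eps>0$. By~(A), we may choose coprime polynomials $P$ and~$P'$ such that $\psi=\max(u_P,u_{P'})$ is within~$\eps$ of~$\ph_w$ at the poles of~$\ph_w$, for all $w\in W$. For every~$w$, the function~$\psi$ is a smooth potential of degree~$d$. Let~$\chi'_w$ be defined like~$\chi_w$, with~$\psi$ in place of~$\ph_w$. It is admissible, and it has an expression~\eqref{eq:adm} with polynomials over~$F'$ that do not depend on~$w$. Replacing~$\chi_w$ by~$\chi'_w$ changes~$I$ by at most $(j+1)\eps$ on~$W$.

By lemma~\ref{lem:res},~\textit{i)}, we may next replace the $j+1$ potentials~$\ph_w$ one after the other by~$u_{P_l}$, with~$P_l$ given by~(A), at the cost of~$\eps$ each time. Lemma~\ref{lem:res},~\textit{ii)}, then gives a principal b-divisor on~$F'$ that is within $2(j+1)\eps$ of~$I$ on~$W$. At every valuation, it is at most
\[\max\big(\log|Q|_\gamma+t_-,\ (j+1)\theta+t_+\big)+(j+1)\theta.\]
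This bound is $\Q$-Cartier and depends neither on~$W$ nor on~$\eps$.
\end{proof}

In particular, the \emph{energy} $\En(w)=T_{\ph_w}\ph_w$ is a $\Q$-Cartier b-divisor on~$F$.

\begin{corollary}\label{cor:max}
Let~$U$ be a normal variety, with function field $F'\subset\Fb$ finite over~$F$, on which~$\En$ is determined. Let $P\in F'[z]$ have degree at most~$d$. If $\|P\|_w\le1$ over every prime divisor of~$U$, then $\|P\|_w\le1$ for every~$w$ centred on~$U$.
\end{corollary}
\begin{proof}
We have $I(P,0,0)(w)\ge\En(w)$, with equality if, and only if, $\|P\|_w\le1$. Apply lemma~\ref{lem:neg} to the nef b-divisor $I(P,0,0)$.
\end{proof}

\begin{corollary}\label{cor:normcartier}
For~$Q$ non-zero as in proposition~\ref{prop:nef}, the map $w\mapsto\log\|Q\|_w$ is a $\Q$-Cartier b-divisor on~$F'$. In particular, $\tau_0,\dots,\tau_d$ are $\Q$-Cartier b-divisors on~$F$.
\end{corollary}
\begin{proof}
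Set $D=d^{j+1}$. Let $a_1(w),\dots,a_D(w)$ be the values of $\log|Q|-\sum_l\ph_w(\xi_l)$ at the tuples of poles of~$\ph_w$, each pole being repeated according to its mass. Their maximum is $a(w)=\log\|Q\|_w$. Let $t=t_+-t_-$ be a $\Q$-Cartier b-divisor on~$F'$, with~$t_\pm$ elementary. Then
\[f(t)=\sum_i\max(a_i-t,0)=D\,\big(I(Q,t_-,t_+)-I(0,t_-,t_+)\big)\]
is $\Q$-Cartier. We have $t+f(t)\ge a$, with equality wherever $t=a$.

Set $t_0=\log|Q|_\gamma-(j+1)\theta$, so that $t_0\le a$. Define finite sets of $\Q$-Cartier b-divisors by $\Ts_0=\{t_0\}$ and
\[\Ts_{\nu+1}=\Ts_\nu\cup\{t+f(t)/s \mid t\in\Ts_\nu,\ s=1,\dots,D\}.\]
Fix~$w$. Assume that $t(w)<a(w)$, and let~$s$ be the number of~$a_i(w)$ that exceed~$t(w)$. The value of $t+f(t)/s$ at~$w$ is their mean. It is at most~$a(w)$, and fewer than~$s$ of the~$a_i(w)$ exceed it. So some $t\in\Ts_D$ satisfies $t(w)=a(w)$. We deduce that $a=\min_{t\in\Ts_D}(t+f(t))$, which is $\Q$-Cartier. The last sentence follows from lemma~\ref{lem:cheb}.
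\end{proof}

\begin{proposition}\label{prop:finite}
For $0\le j\le d$, there is a finite set $\Fs_j\subset\Fb[z]$ of monic polynomials of degree~$j$ that contains a Chebyshev polynomial for~$\ph_w$, for every $w\in\V(\Fb)$.
\end{proposition}
\begin{proof}
We take $\Fs_0=\{1\}$. Assume that $\Fs_0,\dots,\Fs_{j-1}$ are constructed. Choose a smooth alteration~$Y$ of~$F$ whose function field $F'\subset\Fb$ contains the coefficients of their elements. By corollary~\ref{cor:normcartier}, we may assume that~$\En$, the~$\tau_l$ and the $\log\|P\|$, for~$P$ in these sets, are determined on~$Y$. After adjoining roots of the functions that define them, we may assume that they are determined by Cartier divisors.

For $l<j$, the divisors $\log\|P\|-\tau_l$, with $P\in\Fs_l$, are effective. They have no common point, since a valuation centred at such a point would contradict the property of~$\Fs_l$. So~$Y$ is covered by finitely many affine open subsets~$U$ with the following two properties: for each $l<j$, a single $P_l\in\Fs_l$ is a Chebyshev polynomial for all $w\in W(U)$; and, for each $l\le j$, we have $\tau_l=\log|h_l|$ on~$W(U)$ for some $h_l\in F'^*$.

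Fix such a~$U$. For $w\in W(U)$, choose a Chebyshev polynomial of degree~$j$ and write its quotient by~$h_j$ as $z^j/h_j-\sum_{l<j}x_l(w)P_l/h_l$. By orthogonality, for every $(y,t)\in\Fb\times\Fb^j$, we have
\[\Big\|y\,\frac{z^j}{h_j}-\sum_{l<j}t_l\,\frac{P_l}{h_l}\Big\|_w=\max(|y|_w,|t-y\,x(w)|_w).\]
Hence the Chebyshev polynomials of degree~$j$ correspond exactly to the points of the unit polydisc centred at~$x(w)$.

This family of polydiscs over~$U$ satisfies~(a), because the norms are compatible with the Galois action. It satisfies~(b), because $\log\max(1,|x(w)|_w)=\log\|z^j/h_j\|_w$ is $\Q$-Cartier. It satisfies~(c) by corollary~\ref{cor:max}. We conclude by proposition~\ref{prop:hartogs}.
\end{proof}

We can now finish the proof. Let $\Fs=\Fs_0\cup\dots\cup\Fs_d$ and let~$F'$ be a finite extension of~$F$ over which its elements are defined. We claim that, on~$F'(z)$,
\[\ph=\max_{P\in\Fs}\big(\log|P|-\log\|P\|\big).\]
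At the valuations that are trivial on~$F'$, both sides vanish, except at infinity, where both are equal to~$d$. At a valuation given by $(w,\xi)$, the inequality~$\ge$ follows from~\eqref{eq:norm}. For the other one, note that the polynomials~$B_a$ of lemma~\ref{lem:fibre} have norm at most~1. By lemma~\ref{lem:cheb}, each of them is a sum $\sum c_PP$, with $P\in\Fs$ and $|c_P|_w\|P\|_w\le1$. This proves the claim.

By corollary~\ref{cor:normcartier}, the right-hand side is $\Q$-Cartier. Hence~$\ph$ is $\Q$-Cartier on~$F'(z)$, and therefore on~$K$. \qed

\subsection{Proof of theorem~\ref{thm:bounded}}

We will take limits of nef b-divisors over varying fields, so we need approximants of bounded degree. They come from the usual regularisation by multiplier ideals (see~\cite{BFJ} and~\cite{DF}) or by test ideals. We denote by $H_\infty\subset\PP^n$ the hyperplane at infinity and by~$a(v)$ the log discrepancy of~$v$ over~$\PP^n$.

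\begin{lemma}\label{lem:reg}
Let~$\ph$ be a nef b-divisor whose trace on~$\PP^n$ is $dH_\infty$, with $d\in\Z_{\ge0}$. Let $m\ge1$ and let~$S$ be a finite set of divisorial valuations. There is a non-zero polynomial~$Q$ of degree at most $md+2$ such that
\[\big|\log|Q|_v-m\ph(v)\big|\le1+v(H_\infty)+a(v)\qquad(v\in S).\]
\end{lemma}
\begin{proof}
By lemma~\ref{lem:poly}, there are a polynomial~$P$ and $c\in\Q_{>0}$ such that $c\log|P|$ is within~1 of~$m\ph$ on~$S$ and at~$\ord_{H_\infty}$. Let~$D$ be~$c$ times the hypersurface of~$\PP^n$ defined by~$P$, and set $e=\lfloor\deg D\rfloor+1\le md+2$. Let~$\mathfrak a$ be the multiplier ideal of~$D$ in characteristic~0, and its test ideal in positive characteristic. We use three known properties.
\begin{itemize}
\item The sheaf $\mathfrak a\otimes\Os(e)$ is globally generated (see \cite[proposition~9.4.26]{Laz} and \cite[theorem~4.3]{Sch}).
\item We have $v(\mathfrak a)\ge v(D)-a(v)$ (by definition for multiplier ideals; see~\cite[section~2]{Tak} for test ideals).
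\item If~$sD$ is integral, then $\Os(-sD)\subset\mathfrak a^s$ by subadditivity (see \cite[theorem~9.5.20]{Laz} and \cite[proposition~2.11]{BMS}). Hence $v(\mathfrak a)\le v(D)$.
\end{itemize}
A general section~$Q$ of $\mathfrak a\otimes\Os(e)$ satisfies $\log|Q|_v=e\,v(H_\infty)-v(\mathfrak a)$ on~$S$. We conclude by comparing with $c\log|P|_v=(\deg D)\,v(H_\infty)-v(D)$.
\end{proof}

We now argue with ultraproducts, as T.~de Fernex and M.~Musta\c t\u a did for log canonical thresholds (see~\cite{dFM}). Assume that the theorem fails for some~$n$ and~$r$. For each $i\ge1$, choose $(k_i,X_i,H_i,M_i)$ that satisfies the hypotheses but not the conclusion with $C=i$. Fix a non-principal ultrafilter on the indices, to which the words ``almost all'' will refer. The ultraproduct~$\kk$ of the~$k_i$ is an algebraically closed field.

Any finite collection of schemes of finite type, morphisms, divisors and functions over~$\kk$ is defined over a finitely generated subring of~$\kk$. It thus has specialisations over almost all~$k_i$, which we indicate by the subscript~$i$. A constructible property holds over~$\kk$ if, and only if, it holds for almost all~$i$. In particular, a valuation $v=\ord_E$ has specialisations $v_i=\ord_{E_i}$. The order of a given function, the log discrepancy and the restriction to a given subfield of finite index are compatible with specialisation, for almost all~$i$.

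The divisor~$H_i$ embeds~$X_i$ in~$\PP^{n+r-1}$ with degree at most~$r$. Such subvarieties form a bounded family over~$\Z$ (see~\cite[section~6]{Kle}). So the pairs $(X_i,H_i)$ are the specialisations of a pair $(X,H)$ over~$\kk$, where~$X$ is a normal projective variety. Choose a finite linear projection $X\to\PP^n$.

Let~$\ph_i$ be the norm of~$M_i$ along $X_i\to\PP^n$, plus a b-divisor $\log|f|$ chosen so that the trace of~$\ph_i$ on~$\PP^n$ is a multiple of~$H_\infty$. It is integral and nef. The degree of this trace is $(M_i)_{X_i}\cdot H_i^{n-1}$, an integer between~0 and~$r$. So it takes the same value~$d$ for almost all~$i$. By lemma~\ref{lem:neg}, we have $\ph_i\le dH_\infty$ as b-divisors.

\begin{lemma}\label{lem:limit}
There is an integral nef b-divisor~$\ph$ on~$\kk(\PP^n)$ such that, for every~$v$, we have $\ph(v)=\ph_i(v_i)$ for almost all~$i$.
\end{lemma}
\begin{proof}
Let $v=\ord_E$, where~$E$ lies on a model $Z\to\PP^n$ with an ample divisor~$A$. By lemma~\ref{lem:degree},~\textit{i)}, for almost all~$i$, we have
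\[0\le\big(d\,v(H_\infty)-\ph_i(v_i)\big)\,(E\cdot A^{n-1})\le d\,H_\infty\cdot A^{n-1}.\]
So the integers $\ph_i(v_i)$ take the same value for almost all~$i$. This defines~$\ph$.

Given~$m$ and a finite set of valuations over~$\kk$, apply lemma~\ref{lem:reg} to each~$\ph_i$. The resulting polynomials have degree at most $md+2$, so they are the specialisations of a polynomial~$Q$ over~$\kk$. We have $\frac1m\log|Q|\le(d+2)H_\infty$, and $\frac1m\log|Q|$ is within $O(1/m)$ of~$\ph$ on the given set. Hence~$\ph$ is nef.
\end{proof}

By theorem~\ref{thm:cartier}, there is a smooth alteration $Y\to X$ on which~$\ph$ is determined, necessarily by a Cartier divisor~$L$. If~$\kk$ has characteristic~0 or if $n\le3$, we choose~$Y$ birational to~$X$, by resolution of singularities (see~\cite{Hir} and~\cite{CP}).

\begin{lemma}\label{lem:almostall}
For almost all~$i$, the b-divisor~$\ph_i$ is determined on~$Y_i$ by~$L_i$.
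\end{lemma}
\begin{proof}
The divisors $(\ph_i)_{Y_i}$ and~$L_i$ both agree with the pull-back of~$dH_\infty$ outside the prime divisors contracted by $Y_i\to\PP^n$. These are the specialisations of the finitely many prime divisors contracted by $Y\to\PP^n$. By lemma~\ref{lem:limit}, we thus have $(\ph_i)_{Y_i}=L_i$ for almost all~$i$.

Assume that the lemma fails. By lemma~\ref{lem:neg}, for almost all~$i$, there is a point $y_i\in Y_i(k_i)$ such that $\ph_i(\ord_{y_i})<\ord_{y_i}(L_i)$. The~$y_i$ define a point $y\in Y(\kk)$, and the valuations $\ord_{y_i}$ are the specialisations of~$\ord_y$. By lemma~\ref{lem:limit}, we get $\ph(\ord_y)<\ord_y(L)$. This contradicts the choice of~$L$.
\end{proof}

By corollary~\ref{cor:norm}, it follows that~$M_i$ is determined on~$Y_i$ by a Cartier divisor, for almost all~$i$.

Choose a finite morphism of models $Y'\to X'$ together with birational morphisms $Y'\to Y$ and $\pi\colon X'\to X$. Let~$m$ be its degree. If~$Y$ is birational to~$X$, we take $X'=Y'=Y$. Taking norms as in section~\ref{sec:bdiv}, we see that~$m\ph$ is determined on~$X'$ by a Cartier divisor~$L'$, and that~$mM_i$ is determined on~$X'_i$ by a Cartier divisor, for almost all~$i$. By lemma~\ref{lem:almostall}, the b-divisor~$m\ph_i$ is determined by~$L'_i$.

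Let~$A$ be a very ample divisor on~$X'$ such that $A-\pi^*H$ and $A-L'$ are ample. By lemmas~\ref{lem:norm} and~\ref{lem:degree},~\textit{iii)}, the divisor $L'_i-m(M_i)_{X'_i}$ is nef. Hence $A_i-m(M_i)_{X'_i}$ is ample. So $(X'_i,m,A_i)$ satisfies~\textit{i)} and~\textit{ii)} with $C=i$, for almost all $i\ge\max(m,A^n)$.

Finally, assume that $n\le3$, or that~$k_i$ has characteristic~0 or greater than~$i$ for almost all~$i$. In the second case, $\kk$~has characteristic~0. In both cases, $Y$~was chosen birational to~$X$, so $m=1$ and almost all~$X'_i$ are smooth. Thus~\textit{iii)} holds for almost all~$i$ too, which contradicts the choice of the sequence. \qed

\end{document}
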